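\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Quasipolynomial bounds in the sparse counting lemma for $3$-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a counting lemma for sparse $3$-uniform hypergraphs that assumes only the absence of density increments on cylinder intersections of quasipolynomial density. This extends the Kelley--Meka method from graphs to $3$-uniform hypergraphs. The new input is the uniform convexity of the Schatten $3$-norm, which takes the place of spectral positivity. As an application, we give an explicit function whose four-player number-on-forehead complexity is $O(1)$ with randomness and $n^{\Omega(1)}$ without it.
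\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
We begin with the notion of pseudorandomness used in this paper. All sets are finite and carry the uniform measure, and $X_I=\prod_{i\in I}X_i$.

\begin{definition}\label{def:spread}
A \emph{cylinder intersection} in $X_1\times\cdots\times X_k$ is a set $F_1\cap\cdots\cap F_k$, where membership in $F_i$ does not depend on the $i$-th coordinate. A set $A\subseteq X_1\times\cdots\times X_k$ of density $\alpha$ is \emph{$(R,\eps)$-spread} if it has density at most $(1+\eps)\alpha$ on every cylinder intersection of density at least $e^{-R}$.
\end{definition}

For $k=2$ the cylinder intersections are the rectangles. For $k=3$ they are the sets of triangles in tripartite graphs. Our main result says that spreadness, with $R$ polylogarithmic in the inverse density, determines the number of copies of any fixed $3$-uniform hypergraph.

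\begin{theorem}\label{thm:main}
For $v\ge3$ and $\eta\in(0,1/2)$ there is $K\le\eta^{-O_v(1)}$ with the following property. Let $\HH$ be a $3$-uniform hypergraph on $[v]$ and let $L\ge1$. For each $I\in\HH$, let $A_I\subseteq X_I$ be a $(KL^4,1/K)$-spread set of density $\alpha_I\ge e^{-L}$. Then
\[\Big|\E_{x\in X_{[v]}}\prod_{I\in\HH}1_{A_I}(x_I)-\prod_{I\in\HH}\alpha_I\Big|\le\eta\prod_{I\in\HH}\alpha_I.\]
\end{theorem}

\begin{remark*}
The precision $1/K$ does not depend on the densities. The usual Cauchy--Schwarz argument needs a precision that is a power of $\prod_I\alpha_I$.
\end{remark*}

When $\HH$ is a tetrahedron, this gives a density increment by a constant factor for three-dimensional corners.

\begin{corollary}\label{cor:corner}
Let $G$ be a finite abelian group and let $A\subseteq G^3$ have density $\alpha>0$. Suppose that fewer than $\alpha^4|G|^4/2$ pairs $(y,t)\in G^3\times G$ satisfy $y,y+te_1,y+te_2,y+te_3\in A$. Put $e_4=0$. Then there are $i\in[4]$ and a set $B=\bigcap_{j\ne i}B_j$, with each $B_j\subseteq G^3$ invariant under $\{t(e_j-e_i):t\in G\}$, such that $B$ has density at least $\exp(-O(\log^4(2/\alpha)))$ and $A$ has density at least $(1+\Omega(1))\alpha$ on $B$.
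\end{corollary}

The three-dimensional corners theorem is equivalent to a statement about the hyperplane $x_1+x_2+x_3+x_4=0$: a cylinder intersection containing a positive proportion of the hyperplane also contains points off it. Our second theorem proves such a statement, with quasipolynomial bounds, when the hyperplane is replaced by a pseudorandom set.

\begin{definition}\label{def:pseudo}
A function $\DD\colon X_{[4]}\to[0,\infty)$ is \emph{$\tau$-pseudorandom} if
\[\Big|\E_x(\DD(x)-1)h(x_I)\prod_{i<j}b_{ij}(x_i,x_j)\Big|\le\tau\]
for every triple $I\subset[4]$ and all $1$-bounded functions $h$ and $b_{ij}$.
\end{definition}

\begin{theorem}\label{thm:design}
There is an absolute constant $C$ such that the following holds for $L\ge2$. Let $\DD$ be $\exp(-L^C)$-pseudorandom and let $F\subseteq X_{[4]}$ be a cylinder intersection. If $\E\,\DD1_F\ge e^{-L}$, then $\E1_F\ge\exp(-L^C)$.
\end{theorem}

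In the number-on-forehead model, player $i$ sees every input except $x_i$. The nondeterministic complexity of a set is the base $2$ logarithm of the least number of cylinder intersections whose union is that set. It is a lower bound for the deterministic complexity.

\begin{corollary}\label{cor:nof}
Let $n=16\ell$, and regard four $n$-bit inputs as vectors $x_1,\ldots,x_4\in\mathbb{F}_{2^\ell}^{16}$. The set
\[D=\Big\{x:\sum_{t=1}^{16}(x_{1,t}-x_{2,t})x_{3,t}x_{4,t}=0\Big\}\]
has public-coin randomized complexity $O(1)$ and nondeterministic complexity $n^{\Omega(1)}$ in the four-player number-on-forehead model.
\end{corollary}

These results have two limits. We do not prove a counting lemma in uniformity $4$ or higher. We also obtain no new bound for corner-free subsets of $G^3$, since the hyperplane is not pseudorandom and we do not know how to iterate Corollary~\ref{cor:corner} efficiently.

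\subsection{History and previous results}
Leng, Sah, and Sawhney \cite{LSS} proved quasipolynomial bounds in the inverse theorem for the Gowers $U^{s+1}[N]$-norm. Their motivation was the density problem for arithmetic progressions, and they deduced the first improvement for all lengths \cite{LSS2} on the bounds of Gowers \cite{Gow01}. The inverse theorem alone does not give quasipolynomial density bounds, because the passage from a count of progressions to a Gowers norm already loses a power of the density.

Kelley and Meka \cite{KM} avoided this loss for three-term progressions. They showed that a set with no constant-factor density increment on a structured set of quasipolynomial size has the expected number of progressions. A recent preprint of OpenAI \cite{OAI} combines their method with the theorem of \cite{LSS} and obtains quasipolynomial bounds for progressions of every length.

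For patterns in higher dimensions the relevant structures are cylinder intersections, and the relevant counts are hypergraph counts. The counting lemmas of Frankl and R\"odl \cite{FR}, Nagle, R\"odl, and Schacht \cite{NRS}, and Gowers \cite{Gow07} require an error that is small in terms of the densities. The sparse counting lemma of Conlon, Fox, and Zhao \cite{CFZ} removes this requirement, but it assumes a majorant for which the correct counts are already known.

For graphs, the Kelley--Meka method applies. Kelley, Lovett, and Meka \cite{KLM} proved the analogue of Theorem~\ref{thm:main} for triangles, and Filmus, Hatami, Hosseini, and Kelman \cite{FHHK} proved it for all graphs. Jaber, Liu, Lovett, Ostuni, and Sawhney \cite{JLLOS} built on these ideas to obtain quasipolynomial bounds for corners in the plane. The lower bounds in these arguments come from the positivity of the moments of a Gram kernel. We know of no earlier counting lemma of this strength for the tetrahedron.

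The number-on-forehead model is due to Chandra, Furst, and Lipton \cite{CFL}. Beame, David, Pitassi, and Woelfel \cite{BDPW} separated its randomized and deterministic versions by a counting argument. Their explicit examples give lower bounds that are only logarithmic in $n$. The first explicit polynomial separation was that of \cite{KLM}, for three players. To our knowledge Corollary~\ref{cor:nof} is the first for four.

\subsection{Organization of the paper I}
Section~\ref{sec:conv} fixes conventions. Section~\ref{sec:notions} states a relative version of Theorem~\ref{thm:main}, from which our other results follow. We outline its proof in Section~\ref{sec:outline}.

\section{Conventions on complexes and kernels}\label{sec:conv}
\subsection{Complexes}
A \emph{complex} is a family of pairs and triples of vertices that contains all pairs inside each of its triples. Its members are called \emph{edges}. A \emph{weighting} of a complex $\HH$ on $[v]$ is a family of functions $f_I\colon X_I\to[0,\infty)$ for $I\in\HH$. We write
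\[t(\HH)=\E_x\prod_{I\in\HH}f_I(x_I).\]
For a triple $I$, the product of $f_J$ over the three pairs $J\subset I$ is denoted $f_{\partial I}$.

An \emph{$n$-blow-up} of $\HH$ is a complex $\KK$ on $[v]\times[n]$, each of whose edges projects bijectively to an edge of $\HH$. It need not contain all such edges. It inherits the sets $X_i$ and the weighting, so $t(\KK)$ is defined.

\subsection{Schatten norms}
Let $m$ and $m'$ be finite measures on $X$ and $X'$. For a kernel $T\colon X\times X'\to\mathbb{R}$, let $\|T\|_{m,m'}$ be the $\ell^3$-norm of the singular values of the matrix $\sqrt{m(x)}\,T(x,x')\sqrt{m'(x')}$. We use two standard facts. The first is H\"older's inequality,
\begin{equation}\label{eq:holder}
\Big|\int T_1(x,x')T_2(x',x'')T_3(x'',x)\,dm\,dm'\,dm''\Big|\le\|T_1\|_{m,m'}\|T_2\|_{m',m''}\|T_3\|_{m'',m}.
\end{equation}
The second is the Clarkson--McCarthy inequality \cite{McC},
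\begin{equation}\label{eq:clarkson}
\Big\|\frac{T_1+T_2}{2}\Big\|_{m,m'}^3+\Big\|\frac{T_1-T_2}{2}\Big\|_{m,m'}^3\le\frac12\|T_1\|_{m,m'}^3+\frac12\|T_2\|_{m,m'}^3.
\end{equation}

\section{Relative spreadness}\label{sec:notions}
For Theorem~\ref{thm:design} we must count inside graphs that are much sparser than the hypergraphs they support. The next definition allows this. In it, $\lambda$ denotes an arbitrary product $\prod_{i\in I}\lambda_i(x_i)$, and $b$ denotes an arbitrary product $\prod_{J\subset I,\,|J|=2}b_J(x_J)$, with all factors taking values in $[0,1]$.

\begin{definition}\label{def:relative}
Let $K\ge2$ and let $P\ge L\ge1$ be integers. A weighting is \emph{$(K,L,P)$-spread} if the following hold.
\begin{itemize}
\item For each pair $I$ we have $f_I\le e^{P^2}$, $\E f_I\ge1-1/K$, and
\begin{equation}\label{eq:S2}
\E f_I\lambda\le(1+1/K)\E\lambda+e^{-KP^4}.
\end{equation}
\item For each triple $I$ we have $f_I\le e^L$, $\E f_If_{\partial I}\ge1-1/K$, and
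\begin{equation}\label{eq:S3}
\E f_If_{\partial I}b\lambda\le(1+1/K)\E f_{\partial I}b\lambda+e^{-KLP}\E\lambda+e^{-KP^4}.
\end{equation}
\end{itemize}
\end{definition}

Both inequalities are affine in each factor of $b$ and $\lambda$, so it suffices to check them for indicator functions.

\begin{theorem}\label{thm:count}
For $v\ge2$ and $\eta\in(0,1/2)$ there is $K_0\le\eta^{-O_v(1)}$ such that, if $K\ge K_0$, then every $(K,L,P)$-spread weighting of a complex $\HH$ on $[v]$ satisfies $|t(\HH)-1|\le\eta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:count}]
Give weight $1$ to the pairs and weight $1_{A_I}/\alpha_I$ to the triples. Take $K=17K_0$. When its factors are indicators, $b\lambda$ is the indicator of a cylinder intersection. If its density is at least $e^{-KL^4}$, spreadness gives \eqref{eq:S3}. Otherwise the left side of \eqref{eq:S3} is at most $\exp(L-KL^4)\le\exp(-K_0\lceil L\rceil^4)$. So the weighting is $(K_0,\lceil L\rceil,\lceil L\rceil)$-spread.
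\end{proof}

\section{Proof outline}\label{sec:outline}
\subsection{Upper and lower bounds}
Spreadness gives upper bounds for the counts of large blow-ups, by removing one edge at a time. The difficulty is the lower bound. Consider a tetrahedron with no weights on its pairs, and put
\[G(x_1,x_2,x_3)=\E_\xi f_{12w}(x_1,x_2,\xi)f_{23w}(x_2,x_3,\xi)f_{31w}(x_3,x_1,\xi).\]
The fourth face may be supported on a set of density $e^{-L}$. We therefore need to control the lower tail of $G$ at that scale, which calls for moments of order $p\asymp L$.

Write $f_{12w}=1+u$. The $p$-th moment of the contribution of $u$ is an average, over $\xi_1,\ldots,\xi_p$, of traces of products of three matrices. One of these matrices is $\prod_ju(\cdot,\cdot,\xi_j)$. It is tempting to bound this by a high grid norm of $u$, but that norm need not be small. A spread set may be empty on many small boxes, and high grid norms detect such boxes.

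\subsection{Unbalancing by uniform convexity}
We use the Schatten $3$-norm instead. It has three properties.
\begin{itemize}
\item It bounds the trace, by \eqref{eq:holder}.
\item For a nonnegative matrix, it is bounded in terms of counts of complete bipartite graphs (Lemma~\ref{lem:grid}). So it is under control for products of copies of $f_{12w}$.
\item It is uniformly convex. Multiplying a matrix entrywise by $1+u$, where $u$ has mean zero in $\xi$, increases the expected cube of the norm by a fixed multiple of the corresponding quantity for $u$ (Lemma~\ref{lem:convex}).
\end{itemize}
Iterating the last property $Ap$ times produces $\binom{Ap}{p}\ge A^p$ copies of the term we wish to bound. The second property bounds their total by $O(1)^p$. This gains a factor $O(A^{-1/3})$, with $A$ independent of $L$.

Iterating uniform convexity along a martingale in this way is familiar from the work of Pisier \cite{Pis}. In uniformity $4$ one would need a norm on $3$-tensors with the same three properties, and we do not know of one.

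\subsection{Quantitative bounds in the relative setting}
The proof of Theorem~\ref{thm:design} passes to graphs on which $F$ has nearly maximal relative density, following the scheme of \cite{KLM}. If these graphs have density $e^{-P^2}$, then our blow-ups have size only $O(P)$. This is why \eqref{eq:S3} has the error $e^{-KLP}\E\lambda$. Achieving that error costs a factor $\exp(-PL^{O(1)})$ in the density of the graphs, so the parameters are consistent when $P$ is a power of $L$.

\subsection{Organization of the paper II}
Section~\ref{sec:upper} proves the upper bounds, and Section~\ref{sec:kernel} proves the two matrix inequalities. Theorem~\ref{thm:count} is proved in Section~\ref{sec:count}. Section~\ref{sec:decomp} decomposes an arbitrary system of graphs into spread systems, and Section~\ref{sec:design} deduces Theorem~\ref{thm:design}. The corollaries are proved in Appendix~\ref{app:defer}.

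\section{Upper bounds for blow-ups}\label{sec:upper}
\begin{lemma}\label{lem:upper}
Let $K$ be sufficiently large in terms of $v$, and fix a $(K,L,P)$-spread weighting of a complex $\HH$ on $[v]$. Let $\KK$ be an $n$-blow-up of $\HH$. Suppose that $n\le K^{1/3}P$, or that $\KK$ has no triples and $n\le K^{1/3}P^2$. Then
\[t(\KK)\le(1+3/K)^{|\KK|}.\]
\end{lemma}
\begin{proof}
We induct on the number of edges. Suppose first that $\KK$ contains a triple $I$, and fix the variables outside $I$.

The triples that meet $I$ in exactly two vertices contribute a function $b$ of the form in Definition~\ref{def:relative}, multiplied by at most $e^{3vnL}$. The edges that meet $I$ in exactly one vertex contribute a function $\lambda$, multiplied by at most $e^N$, where $N=3vnP^2+3v^2n^2L$. Apply \eqref{eq:S3} and average over the fixed variables. This gives
\[t(\KK)\le(1+1/K)\,t(\KK\setminus\{I\})+e^{3vnL-KLP}t(\KK')+e^{3vnL+N-KP^4}t(\KK'').\]
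Here $\KK'$ consists of the edges that meet $I$ in at most one vertex, and $\KK''$ consists of those disjoint from $I$. All three families on the right are smaller complexes. Since $n\le K^{1/3}P$ and $L\le P$, both exponentials are at most $e^{-K/4}\le1/K$. The bound follows by induction.

If $\KK$ has no triples, argue in the same way with a pair $I$ and \eqref{eq:S2}. The other pairs that meet $I$ contribute at most $\exp(2vnP^2)$, and $2vnP^2\le KP^4/2$.
\end{proof}

\section{Two inequalities for the Schatten norm}\label{sec:kernel}
Both inequalities use the following factorization. Discard the points of measure zero, and write a singular value decomposition $T(x,x')=\sum_i\sigma_i\phi_i(x)\psi_i(x')$, with the $\phi_i$ orthonormal in $L^2(m)$ and the $\psi_i$ orthonormal in $L^2(m')$. Define
\[a_x=(\sigma_i\phi_i(x))_i,\qquad b_{x'}=(\sigma_i\psi_i(x'))_i,\qquad\Phi(x,x')=\langle a_x,b_{x'}\rangle.\]
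Then
\begin{equation}\label{eq:factor}
\|T\|_{m,m'}^3=\int T\Phi\,dm\,dm',\qquad\langle a_x,a_{\tilde x}\rangle=\int T(x,x')T(\tilde x,x')\,dm'(x'),
\end{equation}
and the symmetric identity holds for $\langle b_{x'},b_{\tilde x'}\rangle$.

For positive integers $i,j$, let $\kappa_{i,j}(T)$ be the integral of $\prod_{r\le i,\,s\le j}T(x_r,x'_s)$ with respect to $m^{\otimes i}\otimes m'^{\otimes j}$.

\begin{lemma}\label{lem:grid}
If $T\ge0$ and $q\ge2$ is even, then
\[\|T\|_{m,m'}^3\le\|T\|_\infty^{1/q}\,\kappa_{1,1}(T)^{1-1/q}\,\kappa_{2,q}(T)^{1/(2q)}\,\kappa_{q,2}(T)^{1/(2q)}.\]
\end{lemma}
\begin{proof}
By H\"older's inequality,
\[\int T\Phi\le\kappa_{1,1}(T)^{1-1/q}\|T\|_\infty^{1/q}\Big(\int\Phi^q\Big)^{1/q}.\]
We bound the last integral by the decoupling argument of \cite{KLM}. By Cauchy--Schwarz and \eqref{eq:factor},
\[\int\Phi^q\,dm\,dm'=\Big\langle\int a_x^{\otimes q}\,dm,\int b_{x'}^{\otimes q}\,dm'\Big\rangle\le\kappa_{2,q}(T)^{1/2}\kappa_{q,2}(T)^{1/2}.\qedhere\]
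\end{proof}

The next lemma is the main new ingredient. The weights $s$ and $s'$ account for edges that join the averaged vertex to only one side of the matrix. A subscript $\xi$ indicates that this variable is fixed.

\begin{lemma}\label{lem:convex}
Let $\pi$ be a finite measure in a variable $\xi$, and let $s(x,\xi)$ and $s'(x',\xi)$ be nonnegative. Let $g(x,x',\xi)$ and $g'(x,x',\xi)$ satisfy
\[\int gss'\,d\pi=\int g'ss'\,d\pi=1\]
at every $(x,x')$ with $T(x,x')\ne0$. Write $m_\xi=s_\xi m$ and $m'_\xi=s'_\xi m'$. Then
\begin{align*}
\|T\|_{m,m'}^3&+\frac1{24}\int\|T(g_\xi-g'_\xi)\|_{m_\xi,m'_\xi}^3\,d\pi\\
&\le\int\Big(\frac16\|Tg_\xi\|_{m_\xi,m'_\xi}^3+\frac16\|Tg'_\xi\|_{m_\xi,m'_\xi}^3+\frac13\|T\|_{m_\xi,m'}^3+\frac13\|T\|_{m,m'_\xi}^3\Big)d\pi,
\end{align*}
where products of kernels are taken entrywise.
\end{lemma}
\begin{proof}
Let $\bar g=(g+g')/2$. By \eqref{eq:factor} and the hypothesis,
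\[\|T\|_{m,m'}^3=\int\Big(\int T(x,x')\bar g_\xi(x,x')\langle a_x,b_{x'}\rangle\,dm_\xi\,dm'_\xi\Big)d\pi.\]
The inner integral is the trace of a product of three matrices. The matrix with rows $\sqrt{m_\xi(x)}\,a_x$ has the same Gram matrix as the matrix that defines $\|T\|_{m_\xi,m'}$, by \eqref{eq:factor}. Hence it has the same nonzero singular values. The same holds for the matrix with rows $\sqrt{m'_\xi(x')}\,b_{x'}$ and the norm $\|T\|_{m,m'_\xi}$.

By \eqref{eq:holder} and the inequality of arithmetic and geometric means, the inner integral is at most
\[\tfrac13\big(\|T\bar g_\xi\|_{m_\xi,m'_\xi}^3+\|T\|_{m_\xi,m'}^3+\|T\|_{m,m'_\xi}^3\big).\]
Now bound the first term using \eqref{eq:clarkson}, with $T_1=Tg_\xi$ and $T_2=Tg'_\xi$.
\end{proof}

\section{The counting lemma}\label{sec:count}
\begin{proof}[Proof of Theorem~\ref{thm:count}]
Lemma~\ref{lem:upper} gives $t(\HH)\le1+O_v(1/K)$. We prove the lower bound by induction on the number of edges. The empty complex has $t(\HH)=1$.

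Let $A\ge2$ be an integer. Assume that every proper subcomplex has count at least $1-A^{-4}$, and that $K\ge8A^4$ is large in terms of $v$. We will show that
\begin{equation}\label{eq:goal}
t(\HH)\ge1-O_v(A^{-1/3}).
\end{equation}
Taking $A=O_v(\eta^{-3})$ then closes the induction. There are $O_v(1)$ inductive steps, so $K_0\le\eta^{-O_v(1)}$.

Choose an edge $I$ of the largest size. If no pair of $\HH$ joins $I$ to its complement, then $t(\HH)$ factors, and \eqref{eq:goal} follows from Definition~\ref{def:relative} and the inductive hypothesis. Otherwise, choose $w\in I$ and $z\notin I$ with $\{w,z\}\in\HH$.

\medskip\noindent\textbf{Step 1: Reduction to a moment estimate.}
Let $\nu$ be the product of the weights of the edges that do not contain $w$. Define four functions by averaging, over $x_w$, a product of weights of edges that contain $w$:
\begin{itemize}
\item $G$ uses all these edges, and $G'$ uses all except $I$;
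\item $M$ uses those that do not contain $z$, and $M'$ uses the same edges except $I$.
\end{itemize}
Thus $t(\HH)=\E\nu G$, and $M$ and $M'$ do not depend on $x_z$.

The quantities $\E\nu G'$, $\E\nu M$ and $\E\nu M'$ are counts of proper subcomplexes, so each is at least $1-A^{-4}$. The quantities $\E\nu$, $\E\nu G'^2$, $\E\nu M^2$ and $\E\nu M'^2$ are counts of $2$-blow-ups, so each is at most $1+O_v(1/K)$. Expanding the squares gives
\[\E\nu(M-1)^2+\E\nu(M'-1)^2=O_v(A^{-4}).\]
Let $\GG$ be the set on which $|M-1|\le1/A$ and $|M'-1|\le1/A$. Then $\E\nu1_{\GG^c}=O_v(A^{-2})$, and Cauchy--Schwarz gives $\E\nu1_{\GG^c}G'=O_v(1/A)$.

Put $U=G/M-G'/M'$ on $\GG$, and $U=0$ elsewhere. On $\GG$ we have $G=M(G'/M'+U)$. Therefore
\begin{equation}\label{eq:reduce}
t(\HH)\ge(1-2/A)\,\E\nu1_{\GG}G'-2\,\E\nu|U|\ge1-O_v(1/A)-2\,\E\nu|U|.
\end{equation}

Let $\nu'$ be the product $\nu$ with the weight of the edge $(I\setminus\{w\})\cup\{z\}$ omitted, if that edge is present. Set $p=2P$ if $I$ is a triple, and $p=2P^2$ if $I$ is a pair. In both cases the omitted weight is at most $e^p$. By H\"older's inequality,
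\begin{equation}\label{eq:moment}
\E\nu|U|\le O_v(1)\,(\E\nu'U^p)^{1/p}.
\end{equation}
It now suffices to prove that $\E\nu'U^p\le O_v(A^{-1/3})^p$. Put $n=Ap$.

\medskip\noindent\textbf{Step 2: Expanding the moment when $I$ is a triple.}
Relabel so that $I=\{1,2,w\}$ and $z=3$. Write $\xi$ for $x_w$, and $y$ for the variables outside $\{1,2,3,w\}$. For $J\subseteq\{1,2,3,w\}$, let $f_{[J]}$ be the product of the weights of the edges whose intersection with $\{1,2,3,w\}$ is exactly $J$. For fixed $y$ and distinct $i,j\in[3]$, set
\[c=f_{[\emptyset]},\qquad T_{ij}=f_{[ij]},\qquad s_i=f_{[iw]},\qquad g_{ij}=f_{[ijw]}.\]
Let $m_i$ and $\pi$ be the measures with densities $f_{[i]}$ and $f_{[w]}$. Then
\[M=\int g_{12}s_1s_2\,d\pi,\qquad M'=\int s_1s_2\,d\pi.\]
On $\GG$ put $g=g_{12}/M$, $g'=1/M'$ and $u=g-g'$. Set all three to zero off $\GG$, and let $T=T_{12}1_{\GG}$. Then $U=\int u\,g_{23}g_{31}s_1s_2s_3\,d\pi$.

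A \emph{letter} is a triple of functions $(\phi,r,r')$. We use the five letters
\[\mathsf u=(u,s_1,s_2),\quad\mathsf g=(g,s_1,s_2),\quad\mathsf g'=(g',s_1,s_2),\quad\mathsf r=(1,s_1,1),\quad\mathsf c=(1,1,s_2).\]
For a word $\omega$ with letters $(\phi_j,r_j,r'_j)$, $1\le j\le k$, define
\[a(\omega)=\E_y\,c\int\Big\|T\prod_{j}(\phi_j)_{\xi_j}\Big\|^3_{m_1\prod_j(r_j)_{\xi_j},\ m_2\prod_j(r'_j)_{\xi_j}}\,d\pi(\xi_1)\cdots d\pi(\xi_k).\]
This quantity is nonnegative and does not depend on the order of the letters.

Let $a_{23}$ be the same expression formed from the kernel $T_{23}$, the measures $m_2,m_3$, and $p$ copies of the letter $(g_{23},s_2,s_3)$. Define $a_{31}$ likewise. Expand $U^p$ using variables $\xi_1,\ldots,\xi_p$, and absorb the factors $s_i$ into the measures $m_i$. For fixed $y,\xi_1,\ldots,\xi_p$, the integral over $x_1,x_2,x_3$ has the form \eqref{eq:holder}. A further application of H\"older's inequality gives
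\begin{equation}\label{eq:three}
\E\nu'U^p\le a(\mathsf u^p)^{1/3}a_{23}^{1/3}a_{31}^{1/3}.
\end{equation}

\medskip\noindent\textbf{Step 3: Bounding the nonnegative words.}
We claim that
\begin{equation}\label{eq:positive}
a(\omega)\le e^{O_v(P)}\qquad\text{for all }\omega\in\{\mathsf g,\mathsf g',\mathsf r,\mathsf c\}^n.
\end{equation}
The kernel in $a(\omega)$ is nonnegative. It is bounded entrywise by $(1-1/A)^{-n}\widetilde T$, where $\widetilde T$ is the product of $T_{12}$ and of $(g_{12})_{\xi_j}$ over the positions $j$ of the letter $\mathsf g$. Moreover $\widetilde T\le\exp(P^2+vL+nL)$.

Apply Lemma~\ref{lem:grid} with $q=n$. Its right side is monotone in the kernel and homogeneous of degree $3$. The factors $(1-1/A)^{-3n}$ and $\|\widetilde T\|_\infty^{1/n}$ are both $e^{O_v(P)}$. Now integrate over $y$ and the $\xi_j$, using H\"older's inequality with exponents summing to $(1-1/n)+1/(2n)+1/(2n)=1$. We obtain
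\[a(\omega)\le e^{O_v(P)}\,t(\KK_{1,1})^{1-1/n}\,t(\KK_{2,n})^{1/(2n)}\,t(\KK_{n,2})^{1/(2n)}.\]
Here $\KK_{i,j}$ has $i$ copies of vertex $1$, $j$ copies of vertex $2$, $n$ copies of $w$, and one copy of each vertex outside $\{1,2,3,w\}$. Its edges are the copies of edges of $\HH$ whose weights occur in the integral. It is a complex, because every letter that contributes $g_{12}$ also contributes $s_1$ and $s_2$.

The complex $\KK_{1,1}$ has $O_v(n)$ edges, and the other two have $O_v(n^2)$ edges. Since $n=2AP\le K^{1/3}P$, Lemma~\ref{lem:upper} bounds the product of the three counts, with the stated exponents, by $\exp(O_v(n/K))\le e^{O_v(P)}$. This proves \eqref{eq:positive}. The same argument, again with $q=n$, gives $a_{23},a_{31}\le e^{O_v(P)}$.

\medskip\noindent\textbf{Step 4: Unbalancing.}
For any word $\omega$, the kernel in $a(\omega)$ is supported on $\GG$. On that set $\int gs_1s_2\,d\pi=\int g's_1s_2\,d\pi=1$. Applying Lemma~\ref{lem:convex} to this kernel and integrating gives
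\[a(\omega)+\tfrac1{24}a(\omega\mathsf u)\le\tfrac16a(\omega\mathsf g)+\tfrac16a(\omega\mathsf g')+\tfrac13a(\omega\mathsf r)+\tfrac13a(\omega\mathsf c).\]
Write this as $(1+\mathsf U/24)a\le\mathsf Na$. The operators $\mathsf U$ and $\mathsf N$ act on functions of unordered words. They commute and preserve nonnegativity. Hence $(1+\mathsf U/24)^na\le\mathsf N^na$.

Evaluate this at the empty word, and keep only the term $\mathsf U^p$ on the left. The right side is an average of the quantities in \eqref{eq:positive}. Thus
\[\binom np24^{-p}a(\mathsf u^p)\le e^{O_v(P)}.\]
Since $\binom np\ge A^p$ and $p=2P$, we get $a(\mathsf u^p)\le O_v(1/A)^p$. Together with \eqref{eq:three}, this proves the moment estimate when $I$ is a triple.

\medskip\noindent\textbf{Step 5: The case of graphs.}
If $I=\{1,w\}$ is a pair, then $\HH$ has no triples. This case is the argument of \cite{KLM,FHHK}, which we include in the present notation.

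Let $y$ denote the variables outside $\{1,z,w\}$, and define $c,m_1,m_z,\pi$ as before, relative to these three vertices. Then $M=\int f_I\,d\pi$ and $M'=\int d\pi$. On $\GG$ put $g=f_I/M$ and $u=g-1/M'$, so that $\int u\,d\pi=0$. Set $g=u=0$ off $\GG$. For a word $\omega=\phi_1\cdots\phi_k$ in the letters $g$ and $u$, define
\[a(\omega)=\E_y\,c\int\Big(\int1_{\GG}\prod_j\phi_j(x_1,\xi_j)\,dm_1\Big)^2d\pi(\xi_1)\cdots d\pi(\xi_k).\]
We have $U=\int u\,f_{zw}\,d\pi$. Expanding $U^p$ and applying Cauchy--Schwarz gives $\E\nu'U^p\le a(u^p)^{1/2}t(\KK)^{1/2}$. Here $\KK$ is a blow-up with two copies of $z$ and $p$ copies of $w$, so $t(\KK)\le e^{O_v(p)}$.

Since $u$ is orthogonal to the constants in $L^2(\pi)$, and $1/M'\ge1-1/A$ on $\GG$,
\[(1-1/A)a(\omega)+a(\omega u)\le a(\omega g).\]
Iterating $n$ times gives $\binom np(1-1/A)^na(u^p)\le a(g^n)$. The right side is at most $(1-1/A)^{-2n}$ times the count of an $n$-blow-up with $O_v(n)$ edges and no triples. As $n=2AP^2\le K^{1/3}P^2$, Lemma~\ref{lem:upper} gives $a(g^n)\le e^{O_v(p)}$. Hence $\E\nu'U^p\le O_v(A^{-1/2})^p$.

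In both cases, \eqref{eq:reduce} and \eqref{eq:moment} now give \eqref{eq:goal}.
\end{proof}

\section{Decomposing systems of graphs}\label{sec:decomp}
A \emph{system} consists of a nonempty box $Y=Y_1\times\cdots\times Y_4$ and six graphs $S_{ij}\subseteq Y_i\times Y_j$. Its \emph{point set} $W$ is the set of $x\in Y$ with $(x_i,x_j)\in S_{ij}$ for all $i<j$. The system is \emph{$(R,\delta)$-regular} if each $S_{ij}$ is nonempty and is $(R,\delta)$-spread as a subset of $Y_i\times Y_j$.

The next lemma extends to six graphs a decomposition of Abboud, Fischer, Kelley, Lovett, and Meka \cite{AFKLM} for two graphs. As in their work, vertices of low degree are handled by a recursion in which the total volume decays geometrically.

\begin{lemma}\label{lem:decomp}
There is an absolute constant $C_0$ with the following property. Let $\Lambda$ be a sufficiently large integer, let $R\ge\Lambda$, and consider a system with box $Y$ and point set $W$. Then $W$ can be partitioned into the point sets $W_t$ of at most $\exp(R\Lambda^{C_0})$ systems with boxes $Y^t\subseteq Y$, each labelled good or bad, such that:
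\begin{itemize}
\item each good system is $(R,1/\Lambda)$-regular and has $|Y^t|\ge\exp(-R\Lambda^{C_0})|Y|$;
\item $\sum_{t\text{ good}}|Y^t|\le\Lambda^7|Y|$;
\item $\sum_{t\text{ bad}}|W_t|\le e^{-\Lambda}|Y|$.
\end{itemize}
\end{lemma}
\begin{proof}
Set $\zeta=e^{-2\Lambda}$ and $\Gamma=\Lambda^7$. For $0\le k\le6$, set $\delta_k=\Gamma^{k-8}$ and $R_k=R\Gamma^{9(7-k)}$. Write $\delta=\delta_0$.

\medskip\noindent\textbf{Step 1: Decomposing one graph.}
Fix $k\in[6]$ and a bipartite graph of density at least $\zeta$. If it is not $(R_k,\delta)$-spread, pass to a rectangle that witnesses this, and repeat. After at most $4\Lambda/\delta$ steps we reach a rectangle on which the graph is spread and its density has not decreased. The relative size $\rho$ of this rectangle is at least
\[\exp(-4\Lambda R_k/\delta)\ge\exp(-R_{k-1}/20).\]
Remove the edges in the rectangle, and start again with the remaining graph. Stop when its density is below $\zeta$.

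Each removal multiplies the density by at most $1-\rho$. Thus the relative sizes of the rectangles sum to at most $1+2\Lambda\le3\Lambda$. We have partitioned the graph into spread pieces of density at least $\zeta$ in their rectangles, together with a remainder of density below $\zeta$.

\medskip\noindent\textbf{Step 2: One round.}
Order the six pairs, and process the $k$-th pair at stage $k$. When a spread piece is created, call its density at that moment its \emph{nominal density} $d$. We maintain the following invariant: after stage $k$, each of the first $k$ graphs of an active system has density at least $(1-\delta_k)d$ in the current box.

Consider an active system at stage $k$, and let $ij$ be the $k$-th pair. For each earlier graph on $Y_i\times Y_l$, delete from $Y_i$ the vertices of degree below $(1-\delta_k)d|Y_l|$. Do the same for $Y_j$. The deleted part of the box is a disjoint union of at most two boxes. We \emph{postpone} the systems induced on them, except that a box of relative size below $\zeta$ is declared bad.

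Now apply Step 1 to $S_{ij}$ in the remaining box. Each spread piece gives an active system, and the remainder gives a bad system. The side $Y_l$ of an earlier graph has not changed, since $l\notin\{i,j\}$. The degree condition therefore preserves the invariant.

We check that few vertices are deleted. By the choice of the $R_k$, and since each deletion keeps at least half of the box as we are about to see, the stages after stage $k'$ shrink the box by a factor of at most $e^{R_{k'}/2}$ in total. So in any later box, a graph created at stage $k'$ has density at most $(1+\delta)d$ on every rectangle of relative size at least $e^{-R_{k'}/2}$. Also $e^{-R_{k'}/2}\le\delta\zeta\le\delta d$. If a proportion $\beta$ of the vertices have low degree in this graph at stage $k$, then
\[1-\delta_{k-1}\le\beta(1-\delta_k)+(1+\delta)(1-\beta)+\delta,\]
and so $\beta\le3/\Gamma$. At most four earlier graphs are involved. Hence at most a proportion $12/\Gamma$ of the box is deleted.

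The systems that are active after stage $6$ are declared good. They are $(R,1/\Lambda)$-regular, because $R_{k'}/2\ge R$ and $(1+\delta)/(1-\delta_6)\le1+1/\Lambda$.

\medskip\noindent\textbf{Step 3: Iteration.}
At every stage the active boxes have total size at most $(3\Lambda)^6|Y|$. So the postponed boxes have total size at most
\[72\,\Gamma^{-1}(3\Lambda)^6|Y|\le e^{-2}|Y|,\]
and the bad systems contain at most $18\zeta(3\Lambda)^6|Y|$ points.

Run a new round on each postponed system, and continue for $\Lambda$ rounds in all. Declare the systems postponed in the last round bad; their boxes have total size at most $\zeta|Y|$. Summing the geometric series gives the second and third conclusions.

One round shrinks a box by a factor of at most $e^{R_0}/\zeta$. So all active and postponed boxes have size at least $\exp(-R\Lambda^{O(1)})|Y|$. Their total size is $\Lambda^{O(1)}|Y|$, which bounds their number, and each produces at most three bad systems at each stage. This gives the remaining conclusions.
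\end{proof}

\section{Cylinder intersections and pseudorandom sets}\label{sec:design}
\begin{proof}[Proof of Theorem~\ref{thm:design}]
After increasing $C$, we may assume that $L$ is a large integer. The notation $o(1)$ refers to $L\to\infty$. Put
\[P=2L^3,\qquad\Lambda=L^7,\qquad R=L^{13},\qquad C_1=7C_0+14,\]
so that $R\Lambda^{C_0}=L^{C_1-1}$. We assume that $\DD$ is $\tau$-pseudorandom with $\tau=\exp(-L^{C_1+2})$. Averages over a box $Y$ are written $\E_Y$.

\medskip\noindent\textbf{Step 1: Choosing a system.}
For a system with box $Y\subseteq X_{[4]}$ and point set $W$, define
\[\alpha=\frac{\E\,\DD1_{F\cap W}}{\E\,\DD1_W},\qquad\beta=\frac{|W|}{|Y|},\qquad\gamma=\frac{|Y|}{|X_{[4]}|},\]
with $\alpha=0$ if its denominator vanishes. Among the $(R,1/\Lambda)$-regular systems, choose one that maximizes
\[\alpha\,\beta^{L^{-5}}\gamma^{L^{-C_1}}.\]
The system of complete graphs on $X_{[4]}$ has value at least $e^{-2L}$. Since $\alpha,\beta,\gamma\le1$, the maximizer satisfies
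\begin{equation}\label{eq:sizes}
\alpha\ge e^{-2L},\qquad\beta\ge\exp(-2L^6),\qquad\gamma\ge\exp(-2L^{C_1+1}).
\end{equation}
Let $d_{ij}\ge\beta$ be the density of $S_{ij}$. Put $f_{ij}=1_{S_{ij}}/d_{ij}$ and $\sigma=\prod_{i<j}f_{ij}$. Then $f_{ij}\le e^{P^2}$, and regularity gives
\begin{equation}\label{eq:pair}
\E_Yf_{ij}\lambda\le(1+L^{-7})\E_Y\lambda+\exp(P^2-L^{13}).
\end{equation}
For any fixed $K$, these weights on the sets $Y_i$ are therefore $(K,6L,P)$-spread once $L$ is large. Theorem~\ref{thm:count} gives
\begin{equation}\label{eq:K4}
\E_Y\sigma=\beta\Big/\prod_{i<j}d_{ij}=1+o(1).
\end{equation}

\medskip\noindent\textbf{Step 2: There is no further increment.}
Consider any system with box $Y'\subseteq Y$ and point set $W'$, and put $\rho=|Y'|/|Y|$. We claim that
\begin{equation}\label{eq:noinc}
\E_Y\DD1_{F\cap W'}\le(1+o(1))\,\alpha\,\E_Y1_{W'}+\beta\rho\exp(-L^{9/2}/2)+2\exp(-L^{13}).
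\end{equation}
By pseudorandomness, $\E_Y\DD1_{W''}\le\E_Y1_{W''}+\tau/\gamma$ for the point set $W''$ of any system inside $Y$. This proves the claim when $\rho\le\exp(-L^{13})$.

Otherwise, apply Lemma~\ref{lem:decomp} to $W'$. Suppose that a good piece has $|W_t|/|Y^t|\ge\beta\exp(-L^{9/2})$. By maximality, its value of $\alpha$ is at most
\[\alpha\exp\big(L^{-5}L^{9/2}+L^{-C_1}(L^{C_1-1}+L^{13})\big)=(1+o(1))\alpha.\]
These pieces give the first term of \eqref{eq:noinc}. All the other pieces together contain at most
\[\big(\Lambda^7\beta\exp(-L^{9/2})+e^{-\Lambda}\big)|Y'|\le\beta\exp(-L^{9/2}/2)|Y'|\]
points, which gives the second term. The errors $\tau/\gamma$, summed over at most $\exp(L^{C_1-1})$ pieces, are absorbed by the third term.

\medskip\noindent\textbf{Step 3: Weights on the triples.}
For $I=\{1,2,3\}$, define functions on $Y_I$ by
\[h_I=\alpha^{-1}\E_{x_4\in Y_4}\DD1_Ff_{14}f_{24}f_{34},\qquad f_I=h_I1_{h_I\le e^{6L}}.\]
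Define the weights of the other three triples symmetrically. We verify Definition~\ref{def:relative} for $I$, with parameters $(K,6L,P)$ and any fixed $K$.

First, by the definition of $\alpha$, pseudorandomness and \eqref{eq:K4},
\[\E_Yh_If_{\partial I}=\E_Y\DD\sigma=1+o(1).\]
We show that truncation loses little. Let $G=\E_{x_4}f_{14}f_{24}f_{34}$ and $\widetilde G=\E_{x_4}\DD f_{14}f_{24}f_{34}$, so that $\alpha h_I\le\widetilde G$. Definition~\ref{def:pseudo}, with $h$ the sign of $\widetilde G-G$, gives
\[\E_Yf_{\partial I}|\widetilde G-G|\le\tau e^{6P^2}/\gamma.\]
Lemma~\ref{lem:upper} gives $\E_Yf_{\partial I}G^2\le2$. Where $h_I>e^{6L}$ we have $\widetilde G>e^{4L}$. Considering the cases $G\le\widetilde G/2$ and $G>\widetilde G/2$ shows that at such points
\[\widetilde G\le2|\widetilde G-G|+4e^{-4L}G^2.\]
The mass lost is therefore at most $\alpha^{-1}(2\tau e^{6P^2}/\gamma+8e^{-4L})=o(1)$. Hence $\E_Yf_If_{\partial I}=1+o(1)$.

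Next, let $b$ and $\lambda$ be products of indicator functions on $Y_I$. If $\lambda$ vanishes there is nothing to prove. Otherwise $\sigma b\lambda=1_{W'}/\prod d_{ij}$, where $W'$ is the point set of a system with $\rho=\E_Y\lambda$. By \eqref{eq:noinc}, \eqref{eq:sizes} and \eqref{eq:K4},
\begin{align*}
\E_Yf_If_{\partial I}b\lambda&\le\alpha^{-1}\E_Y\DD1_F\sigma b\lambda\\
&\le(1+o(1))\E_Y\sigma b\lambda+\exp(-L^{9/2}/3)\E_Y\lambda+\exp(-L^{13}/2).
\end{align*}
Remove the factors $f_{14},f_{24},f_{34}$ from $\sigma$ one at a time. For each, fix the two variables not in that pair and apply \eqref{eq:pair}. This gives
\[\E_Y\sigma b\lambda\le(1+o(1))\E_Yf_{\partial I}b\lambda+\exp(-L^{13}/2).\]
Since $6LP=12L^4$ and $P^4=16L^{12}$, the last two displays imply \eqref{eq:S3} for large $L$.

\medskip\noindent\textbf{Step 4: Completing the proof.}
Apply Theorem~\ref{thm:count} to the complex of all pairs and triples in $[4]$. It gives
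\[\E_Y\,\sigma\prod_{|I|=3}f_I\ge1/2.\]
Write $F=F_1\cap\cdots\cap F_4$ as in Definition~\ref{def:spread}. If $f_{123}(x_1,x_2,x_3)>0$, then some point of $F$ has these three coordinates, so $x\in F_4$ for every $x_4$. The same holds for the other triples. The product above is therefore supported on $F$. It is bounded by $\exp(6P^2+24L)$, so
\[\E1_F\ge\tfrac12\gamma\exp(-6P^2-24L)\ge\exp(-L^{C_1+2}).\qedhere\]
\end{proof}

\appendix
\section{Deferred deductions}\label{app:defer}
\begin{proof}[Proof of Corollary~\ref{cor:corner}]
Identify $G^3$ with the hyperplane $x_1+x_2+x_3+x_4=0$ in $G^4$, using the first three coordinates. For each triple $I\subset[4]$, projection to $G^I$ is a bijection on the hyperplane. Let $A_I$ be the image of $A$.

A point $x\in G^4$ has $x_I\in A_I$ for all four triples exactly when $y=(x_1,x_2,x_3)$ and $t=-(x_1+x_2+x_3+x_4)$ give a corner in $A$. By Theorem~\ref{thm:main}, with $\eta=1/3$ and $L=\max(1,\log(1/\alpha))$, some $A_I$ is not $(KL^4,1/K)$-spread.

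Write $I=[4]\setminus\{i\}$. A subset of $G^I$ that does not depend on $x_j$ corresponds to a subset of $G^3$ invariant in the direction $e_j-e_i$. So the cylinder intersection that witnesses the failure of spreadness gives the required set $B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nof}]
Put $Q=2^\ell$ and $\langle x,y,z\rangle=\sum_tx_ty_tz_t$. Player $2$ knows $\langle x_1,x_3,x_4\rangle$, and player $1$ knows $\langle x_2,x_3,x_4\rangle$. The set $D$ is the event that these agree. The players can test this with constant error by comparing $O(1)$ public random parities.

We next show that $\DD=Q1_D$ is $(4/Q)$-pseudorandom, by the Cauchy--Schwarz argument of Babai, Nisan, and Szegedy \cite{BNS}. For a nontrivial additive character $\chi$ of $\mathbb{F}_Q$,
\[\DD(x)-1=\sum_{a\ne0}\chi(a\langle x_1-x_2,x_3,x_4\rangle).\]
Consider a test as in Definition~\ref{def:pseudo}. If $2\in I$, fix $x_2$; otherwise fix $x_1$. Each factor of the test now omits one of the three remaining variables. Three applications of Cauchy--Schwarz bound the contribution of each $a\ne0$ by
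\[\big(\E_{y_1,y_2,y_3}\chi(a\langle y_1,y_2,y_3\rangle)\big)^{1/8}=\mathbb{P}[y_{2,t}y_{3,t}=0\text{ for all }t]^{1/8}\le(2/Q)^2.\]
Summing over $a$ proves the claim. In particular, for large $Q$ we have $\E\,\DD\ge1/2$, and $D$ has density at most $2/Q$.

Suppose that $D$ is a union of at most $2^r$ cylinder intersections, and put $L=r+2$. One of them, say $F$, has $\E\,\DD1_F\ge e^{-L}$. If $\exp(-L^C)\ge4/Q$, then Theorem~\ref{thm:design} shows that $F$ has density at least $4/Q$. This contradicts $F\subseteq D$. Hence $(r+2)^C>\log(Q/4)$, and so $r=\Omega(n^{1/C})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFKLM} A.~Abboud, N.~Fischer, Z.~Kelley, S.~Lovett, and R.~Meka, \emph{New graph decompositions and combinatorial Boolean matrix multiplication algorithms}, STOC 2024.
\bibitem{BNS} L.~Babai, N.~Nisan, and M.~Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. \textbf{45} (1992), 204--232.
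\bibitem{BDPW} P.~Beame, M.~David, T.~Pitassi, and P.~Woelfel, \emph{Separating deterministic from randomized multiparty communication complexity}, Theory Comput. \textbf{6} (2010), 201--225.
\bibitem{CFL} A.~K.~Chandra, M.~L.~Furst, and R.~J.~Lipton, \emph{Multi-party protocols}, STOC 1983.
\bibitem{CFZ} D.~Conlon, J.~Fox, and Y.~Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. \textbf{25} (2015), 733--762.
\bibitem{FHHK} Y.~Filmus, H.~Hatami, K.~Hosseini, and E.~Kelman, \emph{Sparse graph counting and Kelley--Meka bounds for binary systems}, FOCS 2024.
\bibitem{FR} P.~Frankl and V.~R\"odl, \emph{Extremal problems on set systems}, Random Structures Algorithms \textbf{20} (2002), 131--164.
\bibitem{Gow01} W.~T.~Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001), 465--588.
\bibitem{Gow07} W.~T.~Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. \textbf{166} (2007), 897--946.
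\bibitem{JLLOS} M.~Jaber, Y.~P.~Liu, S.~Lovett, A.~Ostuni, and M.~Sawhney, \emph{Quasipolynomial bounds for the corners theorem}, arXiv:2504.07006.
\bibitem{KLM} Z.~Kelley, S.~Lovett, and R.~Meka, \emph{Explicit separations between randomized and deterministic Number-on-Forehead communication}, STOC 2024.
\bibitem{KM} Z.~Kelley and R.~Meka, \emph{Strong bounds for $3$-progressions}, FOCS 2023.
\bibitem{LSS} J.~Leng, A.~Sah, and M.~Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.
\bibitem{LSS2} J.~Leng, A.~Sah, and M.~Sawhney, \emph{Improved bounds for Szemer\'edi's theorem}, arXiv:2402.17995.
\bibitem{McC} C.~A.~McCarthy, \emph{$c_p$}, Israel J. Math. \textbf{5} (1967), 249--271.
\bibitem{NRS} B.~Nagle, V.~R\"odl, and M.~Schacht, \emph{The counting lemma for regular $k$-uniform hypergraphs}, Random Structures Algorithms \textbf{28} (2006), 113--179.
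\bibitem{OAI} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint, 2026, github.com/openai/math.
\bibitem{Pis} G.~Pisier, \emph{Martingales with values in uniformly convex spaces}, Israel J. Math. \textbf{20} (1975), 326--350.
\end{thebibliography}

\end{document}
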